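\documentclass[a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{utheorem}{Theorem}
\newtheorem*{ucorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Eb}{\overline{E}}
\newcommand{\Sb}{\overline{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
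\newcommand{\cU}{\mathcal{U}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Frob}{\mathrm{Frob}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\val}{val}

\title{Intersection cohomology of Shimura varieties of abelian type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the formula conjectured by Kottwitz for the traces of Frobenius and Hecke operators on the intersection cohomology of the Baily--Borel compactification, for all Shimura varieties of abelian type that satisfy the standing hypotheses of the conjecture. The formula holds at every hyperspecial prime, for every coefficient system and for every power of Frobenius.

We deduce it from the formula of Kisin, Shin and Zhu for cohomology with compact support. For very regular coefficients, a Hecke operator at an auxiliary prime removes the boundary terms on both sides. An $\ell$-adic fixed point formula then carries the identity to all coefficients.
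\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This article extends the main theorem of Morel's paper \cite{M3} from Siegel modular varieties to Shimura varieties of abelian type. Its subject is conjecture (10.1) of Kottwitz \cite{K2}, which expresses Frobenius--Hecke traces on intersection cohomology through the stable trace formulas of endoscopic groups. We keep the two hypotheses on the Shimura datum $(G,X)$ under which Kottwitz states the conjecture:
\begin{itemize}
\item[(H1)] the maximal $\Q$-split torus $A_G$ of the center of $G$ is also its maximal $\R$-split torus;
\item[(H2)] the derived group of $G$ is simply connected.
\end{itemize}

In higher rank the conjecture has been established one family at a time. Morel proved it for unitary similitude groups over $\Q$ \cite{M2} and for $\mathrm{GSp}_{2n}$ \cite{M3}. Zhu \cite{Z} proved its analogue for $\mathrm{SO}(n,2)$ over $\Q$, at almost all primes. These proofs compute the boundary terms with the weight truncations of \cite{M1}, and match them with the non-elliptic terms of the trace formulas by identities between discrete series characters that depend on the family (see also \cite{EMR}).

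The companion formula for cohomology with compact support involves only elliptic terms. Kisin, Shin and Zhu \cite{KSZ} proved it for all data of abelian type, leaving the version for intersection cohomology open. We show that the first formula implies the second for every Shimura datum satisfying (H1) and (H2). This is Theorem \ref{th:main}, and its Corollary \ref{cor:abelian} reads as follows.

\begin{utheorem}
Let $(G,X)$ be a Shimura datum of abelian type satisfying \textup{(H1)} and \textup{(H2)}, with reflex field $E$. Let $p\neq\ell$ be a prime, $\fp$ a place of $E$ above $p$, and $K=K_pK^p$ a neat level with $K_p$ hyperspecial. Let $IH^*(V)$ be the $\ell$-adic intersection cohomology of the Baily--Borel compactification of level $K$, with coefficients in an irreducible algebraic representation $V$ of $G$. Then, for every $f=f^p1_{K_p}$ in the Hecke algebra of $K$, every $j\in\Z$, and every element $\sigma$ of the Weil group at $\fp$ lifting the $j$-th power of the geometric Frobenius,
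\[\Tr(\sigma\times f,IH^*(V))=\sum_{(H,s,\eta_0)}\iota(G,H)\,ST^H(f_H^{(j)}).\]
The sum is over the elliptic endoscopic triples of $G$, the $f_H^{(j)}$ are Kottwitz's test functions, and $ST^H$ is the geometric side of the stable trace formula of $H$.
\end{utheorem}

The notation is explained in Section \ref{sec:endo}, and $ST^H$ is the explicit distribution used in \cite{M3} and \cite{Z}. The theorem covers, for instance, unitary groups of arbitrary signatures over totally real fields, Hilbert--Siegel varieties and their quaternionic forms (with rational similitude factor), and the groups $\mathrm{GSpin}(n,2)$. It also has content for compact Shimura varieties, where it settles, under (H1) and (H2), the cancellation problem raised in the introduction of \cite{KSZ} (Corollary \ref{cor:compact}).

\begin{ucorollary}
If moreover $G/A_G$ is anisotropic over $\Q$ and $j$ is large, then the non-elliptic terms of $\sum\iota(G,H)ST^H(f_H^{(j)})$ add up to zero.
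\end{ucorollary}

The proof computes no boundary term. We move the highest weight of $V$ along a ray, obtaining representations $V_0=V,V_1,V_2,\dots$. For large $n$, a spherical Hecke operator at an auxiliary prime kills the boundary cohomology and the non-elliptic terms of each $ST^H$, without killing a given point of the discrete spectrum. This proves the formula for $V_n$. We then show that both sides, as functions of $n$, are $\ell$-adic integrals of linear recurrent sequences. Such a function is determined by its values for large $n$.

Several of these devices have precedents. Separating cuspidal from Eisenstein classes by Hecke eigenvalues is the principle of Manin and Drinfeld. Removing terms of a trace formula by a spherical function with very regular support is in the spirit of Flicker \cite{Fl}. The $\ell$-adic variation of Hecke traces with the weight is central to Urban's work \cite{U}, and we use perfect complexes over group rings as in \cite{D}. The passage from large $j$ to all $j$ is as in \cite[7.1]{M2}. Theorem \ref{th:fixed} is a qualitative substitute for Morel's fixed point formula, valid for every element of the Galois group.

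Besides \cite{KSZ}, we rely on Pink's theorem \cite{P2}, on weighted cohomology \cite{GHM}, on Zucker's conjecture \cite{Lo,SS}, and on the identification of $ST^H$ with Arthur's stable distribution (Theorem \ref{th:peng}). Arthur's stabilization uses the weighted fundamental lemma, proved in \cite{CL} for split groups and in the preprint \cite{HD} in general. The geometric identities of \cite{M3} and \cite{Z} do not need this last input. We do not treat general data failing (H1) or (H2) (but see Remark \ref{rem:H2}), nor primes where the level is not hyperspecial. Outside abelian type our result is conditional on the formula for compact support.

Section \ref{sec:fixed} proves the $\ell$-adic fixed point formula. Section \ref{sec:endo} recalls what we need from endoscopy. Sections \ref{sec:infty} and \ref{sec:aux} contain the local arguments, at the infinite place and at the auxiliary prime. Section \ref{sec:stab} proves the main theorem, and Section \ref{sec:appl} gives applications. The lemma on recurrent sequences is in the appendix.

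\medskip
Throughout, we fix an isomorphism $\Qlb\simeq\C$, and traces on graded spaces are alternating traces. A \emph{measure} on an $\ell$-adic group is a finite $\Qlb$-linear combination of $\Z_\ell$-valued measures on compact subsets. We write $\Omega$ for the absolute Weyl group of $G$ and $R$ for its set of roots.

\section{An $\ell$-adic fixed point formula}\label{sec:fixed}

In this section $(G,X)$ is any Shimura datum satisfying (H1).

\subsection{The boundary}\label{ss:boundary}

For neat $K\subset G(\Af)$, let $S^K$ be the Shimura variety over $E$ and $\Sb^K$ its Baily--Borel compactification. If $K'\subset gKg^{-1}$, we have a finite morphism $T_g:\Sb^{K'}\to\Sb^K$. An algebraic representation $V$ over $\Qlb$ gives a lisse sheaf $\F V$ on $S^K$, and an intersection complex $IC(V)$ on $\Sb^K$ extending $\F V$ placed in degree $0$. We put $IH^*(V)=H^*(\Sb^K_{\Eb},IC(V))$ and $H_c^*(V)=H^*_c(S^K_{\Eb},\F V)$.

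Fix a component $X^+$ of $X$ with stabilizer $G(\Q)_+$. For a subgroup of $G(\Q)$, a subscript $+$ denotes the intersection with $G(\Q)_+$. If $X^*$ is the union of the rational boundary components $F$ of $X^+$, including $X^+$ itself, then
\[\Sb^K(\C)=G(\Q)_+\backslash X^*\times G(\Af)/K.\]
Let $Q_F$ be the parabolic subgroup attached to $F$ and $N_F$ its unipotent radical. Let $J_F\supset N_F$ be Pink's canonical normal subgroup of $Q_F$ (his $P_1$), and put $G_F=J_F/N_F$. Let $C_F$ be the group of elements of $Q_F(\Q)_+$ that act trivially on $G_F$ by conjugation. The following facts are in \cite[Chapters 4, 6, 7, 12]{P1} and \cite[\S3]{P2}.
\begin{itemize}
\item[(a)] $F$ is a component of a Shimura datum for $G_F$, in Pink's sense, which satisfies (H1) and has reflex field $E$. Its Shimura tower $S_F$ has complex points $J_F(\Q)_+N_F(\Af)\backslash F\times J_F(\Af)$.
\item[(b)] Let $K_F$ be the image of $K\cap J_F(\Af)$ in $G_F(\Af)$. The formula $[y,g]\mapsto[y,g]$ defines a morphism $\iota_F:S_F^{K_F}\to\Sb^K$ over $E$, which extends to a finite morphism on the Baily--Borel compactification. The images of the Hecke translates of $\iota_F$ form a stratum $Z_F^K$, which depends only on the $G(\Q)_+$-orbit of $F$.
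\item[(c)] If $F'$ lies in the closure of $F$, then $J_{F'}\subset J_F$. Moreover $F'$ is a boundary component for $G_F$, with the same attached Shimura datum, and the morphisms $\iota$ are compatible.
\item[(d)] $C_F$ acts trivially on $F$, and contains the stabilizer of any point of $F$ in any neat arithmetic subgroup of $G(\Q)_+$.
\end{itemize}

\subsection{Standard sheaves}

A \emph{Hecke sheaf} on a locally closed union of strata is a family $\cL=(\cL^K)$ of $\Qlb$-sheaves over $E$, lisse on each stratum, together with maps $\cL^K\to T_{g*}\cL^{K'}$. We require that these maps be compatible with composition, that they be the identity for $K'=K$ and $g\in K$, and that $\cL^K=(T_{1*}\cL^{K'})^{K/K'}$ when $K'$ is normal in $K$. Hecke complexes are defined in the same way.

The $T_g$ are finite and the stratification is topologically locally trivial. So truncations, and the functors $u^*$, $u^!$, $Ru_*$ for inclusions $u$ of unions of strata, preserve Hecke complexes. The associated long exact sequences are sequences of Hecke sheaves.

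For $y\in F$ and $g\in G(\Af)$, consider the limit over $K$ of the stalks of $\cL^K$ at $[y,g]$. The Hecke maps and the contractibility of $F$ identify all these limits with one space $\cL_F$, on which $Q_F(\Q)_+$ acts. The functor $\cL\mapsto\cL_F$ is exact. By (d), the stalk of $\cL^K$ at $[y,g]$ is the space of invariants of $C_F\cap gKg^{-1}$ in $\cL_F$.

Let $\cR_F$ be the category of representations $\mathcal{W}$ of $Q_F(\Q)_+$ such that:
\begin{itemize}
\item $\mathcal W$ is the union of the subspaces $\mathcal W^{C_F\cap K}$, and these have finite dimension;
\item $J_F(\Q)_+$ acts through a direct sum of irreducible algebraic representations of $G_F$, lying in finitely many isomorphism classes.
\end{itemize}
Since $J_F(\Q)_+$ is Zariski dense in $J_F$, this category is closed under subquotients. For $\Gamma=C_F\cap K$, we write $e_\Gamma$ for the projector of $\mathcal W$ onto $\mathcal W^\Gamma$. It commutes with $G_F$.

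Suppose that $\cL_F\in\cR_F$, and let $g\in J_F(\Af)$. By strong approximation for $N_F$, and because $g$ commutes with $C_F$ modulo $N_F(\Af)$,
\[(C_F\cap gKg^{-1})N_F(\Q)=C_F\cap KN_F(\Af).\]
The right side does not depend on $g$. We therefore have a canonical isomorphism of local systems on $S_F^{K_F}(\C)$,
\begin{equation}\label{eq:std}
\iota_F^*\cL^K\simeq\F(\cL_F^{C_F\cap K}).
\end{equation}

\begin{definition}
A Hecke sheaf $\cL$ is \emph{standard} if, for every $F$, we have $\cL_F\in\cR_F$ and the isomorphisms \eqref{eq:std} are defined over $E$. It is \emph{quasi-standard} if it has a finite filtration with standard graded pieces.
\end{definition}

The condition on \eqref{eq:std} can be checked on stalks, where it says:
\begin{itemize}
\item[$(*)$] if $\tau\in\Aut(\C/E)$ sends $[y,g]\in S_F(\C)$ to $[y',g']$, then the induced map on stalks $\cL_F\to\cL_F$ is the action of $g'_\ell g_\ell^{-1}$.
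\end{itemize}
So subquotients of standard sheaves are standard. Quasi-standard sheaves are then closed under subquotients and extensions.

\begin{theorem}[Pink {\cite[5.3.1 and 4.8]{P2}}]\label{th:pink}
Let $j:S^K\to\Sb^K$ be the inclusion, for a Shimura datum in Pink's sense satisfying \textup{(H1)}. Let $\overline\Gamma$ be the image of $C_F\cap K$ in $Q_F/N_F$. There are isomorphisms over $E$, compatible with Hecke operators,
\[\iota_F^*R^kj_*\F V\simeq\bigoplus_{a+b=k}\F\bigl(H^a(\overline\Gamma,H^b(\mathrm{Lie}\,N_F,V))\bigr).\]
In particular $R^kj_*\F V$ is standard.
\end{theorem}

\begin{lemma}\label{lem:direct}
Let $\cL$ be a standard sheaf on $Z_F$, and $u:Z_F\to\Sb$ the inclusion. Then $R^ku_*\cL$ is standard.
\end{lemma}

\begin{proof}
Fix a boundary component $F'$. Let $F_1$ run through the conjugates of $F$ whose closure contains $F'$, and let $j_1$ be the inclusion of $S_{F_1}$ in its compactification. Base change along the extensions of the $\iota_{F_1}$, combined with \eqref{eq:std}, gives a map
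\[(R^ku_*\cL)_{F'}\longrightarrow\prod_{F_1}\ \varinjlim_K\ \bigl(R^kj_{1*}\F(\cL_{F_1}^{C_{F_1}\cap K})\bigr)_{F'}.\]
By (b) and (c), it commutes with $J_{F'}(\Q)_+$ and with the maps on stalks that occur in $(*)$.

This map is injective. Indeed, take a small distinguished neighbourhood of $[y,1]$ in $\Sb^K(\C)$, with $y\in F'$. Each component of its intersection with $Z_F^K$ is the image of an open subset of some $F_1$. It is finitely covered by the corresponding deleted neighbourhood of $[y,1]$ in the compactification of $S_{F_1}$. Pullback to a finite cover is injective on cohomology with coefficients of characteristic $0$.

By Theorem \ref{th:pink} for $G_{F_1}$, each factor of the product is an algebraic representation of $G_{F'}$ satisfying $(*)$. The $F_1$ form finitely many orbits under $Q_{F'}(\Q)_+$, so only finitely many irreducible representations of $G_{F'}$ occur in all. Hence the product is algebraic and satisfies $(*)$. By Zariski density, so does every subspace stable under $J_{F'}(\Q)_+$.
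\end{proof}

\begin{proposition}\label{prop:ICstd}
The restriction of each $\cH^k(IC(V))$ to each stratum is quasi-standard.
\end{proposition}

\begin{proof}
Call a Hecke complex \emph{good} if it has this property. We claim that, for the inclusion $u$ of a locally closed union of strata $Z$ in $\Sb$, the functor $Ru_*$ preserves good complexes. For a single stratum this follows from Lemma \ref{lem:direct} and the long exact sequences.

In general, let $j$ be the inclusion of a stratum open in $Z$, let $i$ be the inclusion of its complement, and let $A$ be good on $Z$. Then $R(uj)_*j^*A$ is good. The triangle $i^!A\to i^*A\to i^*Rj_*j^*A$ shows that $i^!A$ is good. By induction on the number of strata, $R(ui)_*i^!A$ is good. The triangle $i_*i^!A\to A\to Rj_*j^*A$ now proves the claim.

Truncation and restriction also preserve good complexes. Deligne's formula builds $IC(V)$ from the standard sheaf $\F V$ by these operations.
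\end{proof}

\subsection{Traces on a stratum}

Fix $K$, a $K$-bi-invariant function $f\in C_c^\infty(G(\Af))$, and any $\sigma\in\Gal(\Eb/E)$.

\begin{proposition}\label{prop:stratum}
For each $F$ there are finitely many triples $(\Gamma,\gamma,\mu)$, where $\Gamma$ is a congruence subgroup of $C_F$, $\gamma\in Q_F(\Q)_+$, and $\mu$ is a measure on $G_F(\Q_\ell)$, such that for every standard sheaf $\cL$ on $Z_F$,
\begin{equation}\label{eq:stratum}
\Tr\bigl(\sigma\times f,H_c^*(Z^K_{F,\Eb},\cL^K)\bigr)=\sum_{(\Gamma,\gamma,\mu)}\int\Tr(e_\Gamma\gamma x,\cL_F)\,d\mu(x).
\end{equation}
\end{proposition}

\begin{proof}
The group $D=Q_F(\Q)_+J_F(\Af)$ acts on the tower $S_F$ by
\[[y,g]\cdot\gamma g'=[\gamma^{-1}y,\gamma^{-1}g\gamma g'].\]
This action is defined over $E$, by the functoriality of canonical models, and $\iota_F$ is equivariant. So $D\times\Gal(\Eb/E)$ acts on
\[U=\varinjlim_K H_c^*(S^{K_F}_{F,\Eb},\iota_F^*\cL^K).\]
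The stratum $Z_F^K$ is the disjoint union of the quotients of $S_F$ by the groups $D_g=D\cap gKg^{-1}$, where $g$ runs through the finite set $D\backslash G(\Af)/K$. Its cohomology is therefore $\bigoplus_gU^{D_g}$, the space of $K$-invariants in the representation induced from $U$. Hence the left side of \eqref{eq:stratum} is a finite linear combination, independent of $\cL$, of traces of operators $\sigma e_{D_g}d$ on $U$. Here $d\in D$ and $e_{D_g}$ is the projector onto the invariants.

Put $\Gamma=C_F\cap gKg^{-1}$ and $D'=\Gamma\cdot(J_F(\Af)\cap gKg^{-1})$. The centralizer of $G_F$ in $Q_F$ maps onto $Q_F/J_F$, so the image of $\Gamma$ in this quotient is arithmetic. Therefore $D'$ has finite index in $D_g$, and we are reduced to the operators $\sigma e_{D'}d$, with $d=\gamma g'$.

Let $K_1=(gKg^{-1})_F$, $Y=S_F^{K_1}$ and $W=\cL_F^\Gamma$. Since $\cL$ is standard, $U^{D'}=H_c^*(Y_{\Eb},\F W)$ as Galois modules. On this space $e_{D'}d$ is the Hecke correspondence attached to $d$, acting on the coefficients through $A=e_\Gamma\gamma\in\mathrm{End}(W)$. Note that $Ax=(\gamma x\gamma^{-1})A$ for $x\in G_F$.

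Triangulate the Borel--Serre compactification of $Y(\C)$, and choose lifts to the tower of the simplices that are not in the boundary. Then $R\Gamma_c(Y(\C),\F W)$ is represented by a bounded complex $C^\bullet(W)=W^{r_\bullet}$. Its differentials are matrices over $\Z[K_{1,\ell}]$ that do not depend on $W$, where $K_{1,\ell}$ is the image of $K_1$ in $G_F(\Q_\ell)$. This complex makes sense for all continuous $K_{1,\ell}$-modules. By cellular approximation, the Hecke correspondence is represented by matrices whose entries are rational combinations of operators $Ax$, with $x\in G_F(\Q_\ell)$. These combinations do not depend on $(W,A)$.

It remains to represent $\sigma$. Write $\Z_\ell[[K_{1,\ell}]]$ as the limit of finite group rings $\Lambda_i=(\Z/\ell^i)[K_{1,\ell}/K_{1,\ell}^{(i)}]$. By the comparison theorem, the complex of finite free right $\Lambda_i$-modules $C^\bullet(\Lambda_i)$ represents $R\Gamma_c(Y_{\Eb},\F\Lambda_i)$. So $\sigma$ is represented by a $\Lambda_i$-linear chain map. For every finite left $\Lambda_i$-module $W'$, the projection formula gives a Galois-equivariant isomorphism
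\[R\Gamma_c(Y_{\Eb},\F\Lambda_i)\otimes^L_{\Lambda_i}W'\simeq R\Gamma_c(Y_{\Eb},\F W').\]
Thus the finite nonempty sets of chain maps representing $\sigma$ form an inverse system. An element of the limit is a chain map with entries in $\Z_\ell[[K_{1,\ell}]]$. Applying the projection formula to the finite quotients of a stable lattice in $W$, we see that it induces $\sigma$ on $H_c^*(Y_{\Eb},\F W)$.

The composite of the two chain maps has entries of the form $\int Ax\,d\mu(x)$, with $\mu$ independent of $(W,A)$. Its trace on cohomology is the alternating sum of the traces of its diagonal entries.
\end{proof}

\subsection{The formula}\label{ss:formula}

Let $V$ be irreducible of highest weight $\lambda$, and let $\rho$ be the half sum of the positive roots. Let $P$ be a standard parabolic $\Q$-subgroup, with Levi quotient $M_P$ and nilradical $\fn_P$. By Kostant's theorem, $H^*(\fn_P,V)$ is the sum of the irreducible representations of $M_P$ of highest weights $\omega(\lambda+\rho)-\rho$. Here $\omega$ runs through the minimal coset representatives, and the summand lies in degree the length of $\omega$. Let $H^*(\fn_P,V)_{>0}$ be the sum of those summands for which
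\begin{equation}\label{eq:trunc}
\langle\omega(\lambda+\rho),\varpi\rangle>0
\end{equation}
for all the fundamental coweights $\varpi$ of $P$, taken in the derived group.

We use the following results of \cite[\S\S17, 22, 23]{GHM}; see \cite{GM} for the Hecke action. (The case where the adjoint group is not $\Q$-simple follows from the K\"unneth formula on a finite cover.)
\begin{itemize}
\item There is a Hecke-equivariant map $\pi$ from the reductive Borel--Serre compactification to $\Sb^K(\C)$, and $IC(V)=R\pi_*\mathbf W(V)$, where $\mathbf W(V)$ is the upper middle weighted complex.
\item On the stratum attached to $P$, the cohomology sheaves of $\mathbf W(V)$ are the local systems defined by $H^*(\fn_P,V)_{>0}$.
\item For $y\in F$, the fibre $\pi^{-1}[y,1]$ is the quotient by $C_F\cap K$ of $\coprod X_P^l$. The union is over the parabolic $\Q$-subgroups with $J_F\subset P\subset Q_F$, and $X_P^l$ is the linear factor of the symmetric space of $M_P$. The group $J_F(\Q)_+$ acts trivially on this union.
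\end{itemize}

\begin{theorem}\label{th:fixed}
There are measures $\mu_P$ on the groups $M_P(\Q_\ell)$, depending on $\sigma$ and $f$ but not on $V$, such that
\[\Tr(\sigma\times f,IH^*(V))=\sum_P\int\Tr\bigl(m,H^*(\fn_P,V)_{>0}\bigr)\,d\mu_P(m).\]
\end{theorem}

\begin{proof}
The left side is the sum, over the strata, of the alternating traces on the groups $H_c^*(Z^K_{F,\Eb},\cH^kIC(V))$. Fix $F$. The right side of \eqref{eq:stratum} is an additive function $\theta$ on $\cR_F$. By the refinement theorem for filtrations, $\theta$ extends to finite successive extensions of objects of $\cR_F$. By Propositions \ref{prop:ICstd} and \ref{prop:stratum}, the stratum $Z_F$ contributes
\[\sum_k(-1)^k\theta\bigl((\cH^kIC(V))_F\bigr).\]
This expression involves only the underlying complex of sheaves on $\Sb^K(\C)$.

For $J_F\subset P\subset Q_F$ and an algebraic representation $W$ of $M_P$, put
\[\cU_P^i(W)=\varinjlim_\Gamma H_c^i\Bigl(\Gamma\backslash\coprod_{P'}X^l_{P'},W\Bigr).\]
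Here $P'$ runs through the $Q_F(\Q)_+$-conjugates of $P$, and $\Gamma$ through the congruence subgroups of $C_F$. This is an object of $\cR_F$, on which the normal subgroup $G_F$ of $M_P$ acts through the coefficients. The spectral sequence of the stratification of the fibres of $\pi$ shows that $Z_F$ contributes
\[\sum_P\sum_{i,k}(-1)^{i+k}\,\theta\bigl(\cU^i_P(H^k(\fn_P,V)_{>0})\bigr),\]
where $P$ runs through a finite set of representatives of the conjugacy classes.

Compute $\cU_P^*(W)^\Gamma$ with a finite triangulation, as in the previous proof. This gives a finite expansion
\[\sum_i(-1)^i\Tr\bigl(e_\Gamma\gamma x,\cU_P^i(W)\bigr)=\sum_ha_h\Tr(m_h\phi_h(x),W),\qquad x\in G_F(\Q_\ell).\]
Here $a_h\in\Q$, $m_h\in M_P(\Q)$, and $\phi_h$ is the automorphism of $G_F$ induced by an element of $Q_F(\Q)_+$. None of these depends on $W$ or $x$. We push the measures $\mu$ forward by $x\mapsto m_h\phi_h(x)$, conjugate $P$ to a standard parabolic subgroup, and add.
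\end{proof}

For the rest of the article, fix an element $\beta$ of the root lattice that is a positive multiple of the projection of $\lambda+\rho$ to the span of the roots. For $n\geq0$, let $V_n$ have highest weight $\lambda+n\beta$, and put $\Lambda_n=\lambda+\rho+n\beta$. The $V_n$ have the same central character, and
\begin{equation}\label{eq:regular}
|\langle\Lambda_n,\alpha^\vee\rangle|\geq n\qquad(\alpha\in R).
\end{equation}
By the choice of $\beta$, the set of $\omega$ satisfying \eqref{eq:trunc} for $V_n$ is independent of $n$.

\begin{corollary}\label{cor:qr}
The sequence $n\mapsto\Tr(\sigma\times f,IH^*(V_n))$ is quasi-recurrent in the sense of Definition \ref{def:qr}.
\end{corollary}

\begin{proof}
The summand of $H^*(\fn_P,V_n)_{>0}$ indexed by $\omega$ has highest weight $\omega(\lambda+\rho)-\rho+n\omega\beta$. By Weyl's formula, its character at a regular element $m$ of a maximal torus is, as a sequence in $n$, annihilated by the polynomial
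\[\prod_{\omega'\in\Omega_{M_P}}\bigl(T-(\omega'\omega\beta)(m)\bigr).\]
The coefficients of this polynomial extend to regular class functions on $M_P$, and its constant term vanishes nowhere. By density the recurrence holds for all $m\in M_P(\Q_\ell)$. Now apply Theorem \ref{th:fixed}.
\end{proof}

Let $v$ be a prime at which $G$ is split and $K$ is hyperspecial. Identify the spherical Hecke algebra $\cH_v$ with the $\Omega$-invariant regular functions on the dual torus $\widehat T$. Write $e^x$ for the monomial attached to a cocharacter $x$. A Satake parameter is an $\Omega$-orbit in $\widehat T$.

\begin{lemma}\label{lem:eigen}
\textup{(i)} There is a compact subset of $\widehat T$ containing the Satake parameters at $v$ that occur in $IH^*(V_n)$, for all $n$.

\textup{(ii)} Let $B\subset\widehat T$ be compact and $\Omega$-stable, and let $\partial=\Sb^K-S^K$. For large $n$, no Satake parameter occurring in $H^*(\partial_{\Eb},IC(V_n))$ lies in $B$.
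\end{lemma}

\begin{proof}
(i) By \cite{Lo,SS} and \cite{BC}, these parameters come from discrete automorphic representations. These are unitary after a twist that depends only on the central character of $V_n$. Unitary spherical representations have Satake parameters in a compact set.

(ii) Use the complex $\mathbf W(V_n)$. The parameters in question occur in the compactly supported cohomology of the stratum attached to some $P\neq G$, with coefficients in a summand $W$ of $H^*(\fn_P,V_n)_{>0}$. Let $\omega$ be the index of $W$. On this cohomology $\cH_v$ acts through the unnormalized constant term along $P$.

Let $x$ be a cocharacter that is a positive multiple of a fundamental coweight of $P$. The rational central element $x(v)$ of $M_P$ acts trivially on the symmetric space. It therefore acts on the cohomology of the locally symmetric spaces of $M_P$ by the scalar $v^{\pm\langle\omega\Lambda_n-\rho,x\rangle}$. Its components away from $v$ lie in a compact group, so they act with finite order. Hence each parameter has a representative $c$ such that
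\[\bigl|\log_v|e^x(c)|\bigr|=\langle\omega\Lambda_n,x\rangle+O(1).\]
By \eqref{eq:trunc} we have $\langle\omega\beta,x\rangle>0$, so this tends to infinity with $n$.
\end{proof}

\section{Endoscopy}\label{sec:endo}

From now on we assume (H1) and (H2). Measures and transfer factors are normalized as in \cite{K2,KSZ}.

\subsection{The distribution $ST^H$}

Let $H$ be a quasi-split group over $\Q$ that is \emph{cuspidal}, meaning that $(H/A_H)_\R$ has an anisotropic maximal torus. Let $h=h^\infty h_\infty$, where $h_\infty$ transforms under $A_H(\R)^0$ by a quasi-character and is stable cuspidal. Kottwitz's distribution (see \cite[5.2]{M3}) has the form $ST^H=\sum_MST_M^H$, with $M$ running through the conjugacy classes of cuspidal Levi subgroups, and
\begin{equation}\label{eq:ST}
ST^H_M(h)=\sum_\gamma a_M(\gamma)\,SO_\gamma(h^\infty_M)\,\Psi_M(\gamma,h_\infty).
\end{equation}
Here $\gamma$ runs through the semisimple stable classes of $M(\Q)$ that are elliptic over $\R$, and $h_M^\infty$ is the constant term. The coefficient $a_M(\gamma)$, in which we include the order of the Weyl group of $M$, is independent of $h$ and invariant under translation by $A_M(\Q)$. Finally
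\[\Psi_M(\gamma,h_\infty)=\sum_\Pi\Phi_M(\gamma^{-1},\Theta_\Pi)\Tr\Pi(h_\infty).\]
In this sum $\Pi$ runs through the discrete series $L$-packets and $\Theta_\Pi$ is the stable character. The function $\Phi_M(\cdot,\Theta_\Pi)$ is the continuous extension of $|D_M^H|^{1/2}\Theta_\Pi$ to an elliptic maximal torus $T_M$ of $M_\R$ \cite[\S4]{A1}.

Only finitely many $\gamma$ contribute to \eqref{eq:ST}, and they lie in a finite set that depends only on $h^\infty$. The term $M=H$ is the elliptic part $ST^H_e$.

\subsection{The test functions}

Fix $p\neq\ell$, a level $K=K_pK^p$ with $K_p$ hyperspecial, and a function $f=f^p1_{K_p}$. Fix a place $\fp$ of $E$ of residue degree $a$ over $p$, and a geometric Frobenius element $\Fr$ at $\fp$. For each elliptic endoscopic triple $(H,s,\eta_0)$, extend $\eta_0$ to an $L$-embedding $\eta$. This is possible by (H2).

Kottwitz \cite[\S7]{K2} defines functions $f_H^{(j)}=f_H^p\,f_{H,p}^{(j)}\,f_{H,\infty}$. They vanish unless $H$ is unramified at $p$ and the elliptic maximal tori of $G_\R$ come from $H$. We consider only such $H$. They are cuspidal, with $A_H=A_G$. We use the following properties, which are insensitive to sign conventions.
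\begin{itemize}
\item[(T1)] $f_H^p$ is a Langlands--Shelstad transfer of $f^p$ (it exists by \cite{W,N}).
\item[(T2)] $f^{(j)}_{H,p}$ is the product of a quasi-character $\chi_p$ of $H(\Q_p)$, attached to a cocycle with values in $Z(\widehat H)$, and of the spherical function with Satake transform
\[c\longmapsto\Tr\bigl(u\cdot r((c\rtimes\Frob_p)^{aj})\bigr).\]
Here $r$ is a representation of $\widehat H\rtimes\Frob_p^{a\Z}$, algebraic on $\widehat H$, and $u$ is a semisimple automorphism of $r$. None of $\chi_p$, $r$, $u$ depends on $j$. The representation $r$ is obtained from Langlands's $r_{-\mu}$ through $\eta$ and a twist by half the dimension, and $u$ comes from $s$. We use this formula to define $f_{H,p}^{(j)}$ for all $j\in\Z$.
\item[(T3)] $f_{H,\infty}=\sum_i\epsilon_if_{\varphi_i}$. The $\varphi_i$, indexed by $\Omega_H\backslash\Omega$, are the discrete parameters of $H_\R$ such that $\eta\circ\varphi_i$ is the parameter attached to the dual of $V$. The function $f_{\varphi_i}$ is the average of the pseudo-coefficients of the packet of $\varphi_i$, and $\epsilon_i$ does not depend on $V$.
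\end{itemize}

If a local component of $f$ is spherical for a hyperspecial subgroup and $H$ is ramified at that place, then its transfer is zero \cite[7.5]{K1}. So only finitely many $H$ contribute. If $H$ and $\eta$ are unramified at that place, the transfer is given by the natural map on Satake transforms \cite{Ha,N}.

\subsection{Results of Kisin--Shin--Zhu, Kottwitz and Peng}

Consider the following statement about $(G,X)$ and $\fp$.
\begin{itemize}
\item[(C)] For all $K^p$, $V$ and $f^p$, the module $H_c^*(V)$ is unramified at $\fp$. Moreover, for $j$ large enough in terms of these data,
\[\Tr(\Fr^j\times f,H_c^*(V))=\sum_{(H,s,\eta_0)}\iota(G,H)\,ST_e^H(f_H^{(j)}).\]
\end{itemize}

\begin{theorem}[{\cite[Theorem 1]{KSZ}}]\label{th:KSZ}
Statement \textup{(C)} holds if $(G,X)$ is of abelian type.
\end{theorem}

\begin{theorem}[Kottwitz, Peng]\label{th:peng}
Let $H$ be quasi-split and cuspidal, and let $h_\infty$ be stable cuspidal. Then $ST^H(h)$ is the value at $h$ of Arthur's stable trace formula \cite{A2}. It is therefore equal to its discrete part $S^H_{\mathrm{disc}}(h)$.
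\end{theorem}

Kottwitz's work on this formula is unpublished. A proof is given in \cite{Pe}; see also the discussion in the introduction of \cite{Z}. We need only the following consequence.

\begin{lemma}\label{lem:spectral}
Let $H$ be unramified at $p$ and split at $v\neq p$. Fix $h^{v,p}\in C_c^\infty(H(\Af^{v,p}))$, a quasi-character $\chi_p$ as in \textup{(T2)}, and a quasi-character of $A_H(\R)^0$. There is a compact set $B\subset\widehat T$ with the following property. For each stable cuspidal $h_\infty$ with this central character, there is a finite expansion
\[ST^H\bigl(h^{v,p}\,h_v\,(\chi_ph_p)\,h_\infty\bigr)=\sum_kd_k\,h_v(c_k)\,h_p(c'_k),\qquad c_k\in B,\]
valid for all spherical $h_v$ and $h_p$, identified with their Satake transforms.
\end{lemma}

\begin{proof}
Unwind the inductive definition of $S^H_{\mathrm{disc}}$ \cite[\S\S3.2--3.3]{A3}. It becomes a linear combination of discrete parts $I^{H'}_{\mathrm{disc}}(h^{H'})$ of invariant trace formulas, where $H'$ runs through central extensions of iterated endoscopic groups. Endoscopic groups ramified at a place where the function is spherical contribute zero. So the $H'$ lie in a finite set independent of $h_v$, $h_p$ and $h_\infty$. At $v$ and $p$, the transfers are given by maps on Satake transforms, up to fixed twists.

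For a given level and given infinitesimal characters, each $I_{\mathrm{disc}}^{H'}$ is a finite combination of characters of irreducible representations. These are unitary up to a twist determined by the central character on $A_H(\R)^0$. Their Satake parameters at $v$ thus lie in a compact set independent of $h_\infty$.
\end{proof}

\section{Calculations at the infinite place}\label{sec:infty}

Fix $H$ and a cuspidal Levi subgroup $M$ of $H$. We view the roots of $T_M$ in $H$ as elements of $R$. Since $M$ is cuspidal, the coroot of a real root is a cocharacter of $A_M$, and a positive multiple of a real root extends to a $\Q$-rational character of $M$. If $M\neq H$, then $T_M$ is not a fundamental torus of $H_\R$, so it has a real root.

Write $\Psi_n(\gamma)=\Psi_M(\gamma,f_{H,\infty})$ when the coefficient system is $V_n$.

\begin{lemma}\label{lem:infty}
Let $\gamma\in T_M(\R)$.

\textup{(i)} The sequence $n\mapsto\Psi_n(\gamma)$ is annihilated by a polynomial with nonzero constant term.

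\textup{(ii)} Let $\alpha$ be a real root. Let $I$ be a compact interval such that no real root has absolute value $1$ at $\gamma\alpha^\vee(e^y)$ for any $y\in I$. Then, on $I$, the function $y\mapsto\Psi_n(\gamma\alpha^\vee(e^y))$ is a linear combination of the functions $e^{y\langle\Lambda_n,\alpha'^\vee\rangle}$, $\alpha'\in R$.
\end{lemma}

\begin{proof}
By (T3), $\Psi_n(\gamma)=\sum_i\epsilon_i\Phi_M(\gamma^{-1},\Theta_{\varphi_i})$. Replacing $V$ by $V_n$ translates the Harish-Chandra parameter of $\varphi_i$ by $n\beta_i$, where $\beta_i$ is an $\Omega$-conjugate of $-\beta$ lying in the same Weyl chamber as that parameter. Let $\nu_i+n\beta_i$ be the resulting infinitesimal character. It is an $\Omega$-conjugate of $-\Lambda_n$, up to a term orthogonal to the coroots of $H$.

The constants in Harish-Chandra's formula for a stable discrete series character depend on the parameter only through its chamber (see \cite[\S4]{A1} and \cite[\S\S3--4]{GKM}). For regular $\gamma$, that formula therefore reads
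\[\Phi_M(\gamma,\Theta_{\varphi_i})=\sum_{\omega\in\Omega_H}c_\omega(\gamma)\,(\omega\beta_i)(\gamma)^n,\]
with $c_\omega$ independent of $n$. Moreover, for $Y\in\mathrm{Lie}\,A_M(\R)$,
\[c_\omega(\gamma\exp Y)=c_\omega(\gamma)e^{\langle\omega\nu_i,Y\rangle},\]
provided that no real root takes the value $1$ on the segment from $\gamma$ to $\gamma\exp Y$.

For regular $\gamma$, the first formula gives (i), with the polynomial $\prod_{i,\omega}(T-(\omega\beta_i)(\gamma)^{-1})$. The two formulas together give (ii), because $\langle\omega(\nu_i+n\beta_i),\alpha^\vee\rangle$ has the form $\langle\Lambda_n,\alpha'^\vee\rangle$. Both assertions extend to all $\gamma$ by the continuity of $\Phi_M$.
\end{proof}

\section{Orbital integrals at an auxiliary prime}\label{sec:aux}

Assume that $K$ and $f$ are products of local factors. Choose a prime $v\neq p$ such that:
\begin{itemize}
\item $K_v$ is hyperspecial and $f_v=1_{K_v}$;
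\item $G$ and all the contributing $H$ are split at $v$;
\item their embeddings $\eta$ are unramified at $v$, and the transfer factors at $v$ have the unramified normalization.
\end{itemize}
For $t\in\cH_v$, let $f[t]$ be $f$ with its component at $v$ replaced by $t$, and let $f[t]_H^{(j)}$ be the corresponding test functions. Their component at $v$ is $t^H(c)=t(cc_H)$, for a fixed $c_H\in Z(\widehat H)$. No new $H$ contributes.

For each $H$ and each cuspidal Levi subgroup $M\neq H$, choose a real root $\alpha_M$ of $T_M$. Choose an integer $m\geq1$ such that, for all these pairs, the element $z_M=\alpha_M^\vee(v^m)\in A_M(\Q)$ has the following property: translation by its components away from $v$ and $\infty$ fixes the corresponding factor of $(f_H^{(j)})^\infty_M$, for every $j$. Any sufficiently divisible $m$ will do, because $v$ is a unit away from $v$ and, by (T2), the level at $p$ does not depend on $j$.

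Choose also a regular cocharacter $\xi$ of the maximal torus of $G$. Define elements of $\cH_v$ by
\[t_n=\prod_{\alpha,\alpha'\in R}\bigl(e^{m\alpha^\vee}-v^{m\langle\Lambda_n,\alpha'^\vee\rangle}\bigr),\qquad b_N=\sum_{\omega\in\Omega}e^{N\omega\xi}.\]

\begin{proposition}\label{prop:kill}
Fix $n\geq0$ and $t\in\cH_v$, and take $V_n$ as the coefficient system. If $N$ is large enough, and $j$ is large enough in terms of $N$, then
\[ST_M^H\bigl(f[t\,t_n\,b_N]_H^{(j)}\bigr)=0\]
for every $H$ and every $M\neq H$.
\end{proposition}

\begin{proof}
Put $\alpha=\alpha_M$ and $z=z_M$. Let
\[\nabla(T)=\prod_{\alpha'\in R}\bigl(T-v^{m\langle\Lambda_n,\alpha'^\vee\rangle}\bigr).\]
On Satake transforms, the constant term along $M$ is the inclusion of the $\Omega_H$-invariants into the $\Omega_M$-invariants. The monomial $e^{m\alpha^\vee}$ is $\Omega_M$-invariant. It acts by translation by the component of $z$ at $v$, and it takes the value $1$ at $c_H$. Hence the component at $v$ of the constant term of our test function is
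\[\nabla(e^{m\alpha^\vee})\cdot t'\cdot b_N^H,\]
where $t'$ is a spherical function on $M(\Q_v)$ that does not depend on $N$ or $j$.

Let $h$ be the function on $M(\Af)$ with component $t'b_N^H$ at $v$, and with the same components as $(f_H^{(j)})^\infty_M$ elsewhere. Make the substitutions $\gamma\mapsto z^k\gamma$ in \eqref{eq:ST}. By the choice of $m$ and the invariance of $a_M$, we obtain
\begin{equation}\label{eq:moved}
ST_M^H\bigl(f[t\,t_n\,b_N]_H^{(j)}\bigr)=\sum_\gamma a_M(\gamma)\,SO_\gamma(h)\,\bigl(\nabla(\tau_z)\Psi_n\bigr)(\gamma),
\end{equation}
where $(\tau_z\Psi)(\gamma)=\Psi(z\gamma)$.

By Lemma \ref{lem:infty}(ii), there is a constant $C$ such that $(\nabla(\tau_z)\Psi_n)(\gamma)=0$ whenever
\begin{equation}\label{eq:far}
\bigl|\log|\alpha'(\gamma)|\bigr|>C\quad\text{for all real roots }\alpha'.
\end{equation}
Indeed, for $C$ large, the segment from $\gamma$ to $z^{|R|}\gamma$ then satisfies the hypothesis of that lemma, and $\nabla(\tau_z)$ annihilates each of the exponentials that occur. It remains to show that $SO_\gamma(h)\neq0$ implies \eqref{eq:far}.

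Let $\chi$ be a $\Q$-rational character of $M$ extending a positive multiple of a real root, and suppose that $SO_\gamma(h)\neq0$. We estimate $\chi(\gamma)$ at each finite place. In what follows $O(1)$ is uniform in $\gamma$, $N$ and $j$.

At $v$, the monomials of $t'b_N^H$ show that
\[\val_v\chi(\gamma)=N\langle\chi,\omega\xi\rangle+O(1)\]
for some $\omega\in\Omega$. On every maximal torus of $M$, the character $\chi$ is a nonzero multiple of a root. As $\xi$ is regular, $\langle\chi,\omega\xi\rangle\neq0$.

At $p$, view $\chi$ as a Galois-fixed central cocharacter of $\widehat M$. Replacing $c$ by $c\chi(y)$ multiplies $(c\rtimes\Frob_p)^{aj}$ by $\chi(y)^{aj}$. So (T2) shows that $\val_p\chi(\gamma)=jk$, with $k$ in a finite set of integers independent of $j$.

At the other finite places $h$ is a fixed compactly supported function. The product formula now gives
\[\log|\chi(\gamma)|_\infty=jk\log p+N\langle\chi,\omega\xi\rangle\log v+O(1).\]
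If $k=0$, this is large in absolute value once $N$ is large. If $k\neq0$, it is large in absolute value once $j$ is large in terms of $N$. This proves \eqref{eq:far}, so every term of \eqref{eq:moved} vanishes.
\end{proof}

\section{Stabilization}\label{sec:stab}

\begin{theorem}\label{th:main}
Let $(G,X)$ be any Shimura datum satisfying \textup{(H1)} and \textup{(H2)}, and assume that \textup{(C)} holds at $\fp$. Then, for every irreducible $V$, every $f=f^p1_{K_p}$, every $j\in\Z$ and every element $\tau$ of the inertia group at $\fp$,
\[\Tr(\tau\Fr^j\times f,IH^*(V))=\sum_{(H,s,\eta_0)}\iota(G,H)\,ST^H(f_H^{(j)}).\]
\end{theorem}

\begin{corollary}\label{cor:abelian}
If $(G,X)$ is of abelian type and satisfies \textup{(H1)} and \textup{(H2)}, then this formula holds at every place above a prime $p\neq\ell$ at which $K$ is hyperspecial.
\end{corollary}

\begin{proof}
Combine Theorems \ref{th:main} and \ref{th:KSZ}.
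\end{proof}

\begin{remark}\label{rem:H2}
Hypothesis (H2) serves only to provide the embeddings $\eta$ and to quote \cite{KSZ} in Kottwitz's form. So the implication in Theorem \ref{th:main} also holds for the special orthogonal groups of \cite{Z}, for which these embeddings exist.
\end{remark}

\begin{proof}[Proof of Theorem \ref{th:main}]
By linearity, and after shrinking $K^p$, we may assume that $K$ and $f$ are products of local factors. Choose $v$, $m$ and $\xi$ as in Section \ref{sec:aux}. For $t\in\cH_v$, put
\[\delta_n(t,j)=\Tr(\tau\Fr^j\times f[t],IH^*(V_n))-\sum_{(H,s,\eta_0)}\iota(G,H)\,ST^H(f[t]_H^{(j)}),\]
where the test functions are those attached to $V_n$. We must show that $\delta_0(1,j)=0$.

\emph{The spectral expansion.} Decompose $IH^*(V_n)$ into generalized eigenspaces for $\cH_v$, and apply Lemma \ref{lem:spectral} to each $H$. With Lemma \ref{lem:eigen}(i), this gives a compact $\Omega$-stable set $B\subset\widehat T$, independent of $n$, and an expansion
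\begin{equation}\label{eq:expansion}
\delta_n(t,j)=\sum_{c\in\Sigma_n}d_c(j)\,t(c).
\end{equation}
Here $\Sigma_n$ is a finite set of Satake parameters contained in $B$. By (T2), each $d_c(j)$ is a finite sum of terms $\Tr(A_1A_2^j)$ with $A_2$ an invertible matrix. So if $d_c(j)$ vanishes for large $j$, it vanishes for all $j\in\Z$.

\emph{Very regular coefficients.} Take $n$ so large that Lemma \ref{lem:eigen}(ii) holds for $B$ and that $t_n$ has no zero on $B$. The second condition can be met because of \eqref{eq:regular}.

Let $c\in\Sigma_n$. Choose $t\in\cH_v$ with $t(c)=1$ that vanishes at the other points of $\Sigma_n$, and at the finitely many parameters occurring in $H^*(\partial_{\Eb},IC(V_n))$. The sequence $N\mapsto b_N(c)$ is a sum of $|\Omega|$ geometric sequences with nonzero ratios, and $b_0(c)=|\Omega|$. So it does not vanish for all large $N$. Choose $N$ such that $b_N(c)\neq0$ and Proposition \ref{prop:kill} applies. Put $t''=t\,t_n\,b_N$.

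The operator $t''$ is nilpotent on $H^*(\partial_{\Eb},IC(V_n))$, and it commutes with $f$ and with the Galois action. Therefore, for large $j$,
\begin{align*}
\Tr(\tau\Fr^j\times f[t''],IH^*(V_n))&=\Tr(\tau\Fr^j\times f[t''],H_c^*(V_n))\\
&=\sum\iota(G,H)\,ST_e^H(f[t'']_H^{(j)})\\
&=\sum\iota(G,H)\,ST^H(f[t'']_H^{(j)}).
\end{align*}
The first equality comes from the long exact sequence of the boundary, the second from (C), and the third from Proposition \ref{prop:kill}. By \eqref{eq:expansion}, we have $d_c(j)\,t_n(c)\,b_N(c)=0$ for large $j$. So $d_c$ vanishes identically. As $c$ was arbitrary,
\begin{equation}\label{eq:large}
\delta_n(1,j)=0\quad\text{for all large $n$ and all }j\in\Z.
\end{equation}

\emph{All coefficients.} Fix $j\in\Z$. The finite part of $f_H^{(j)}$ does not depend on $n$. By \eqref{eq:ST} and Lemma \ref{lem:infty}(i), the sequence $n\mapsto ST^H(f_H^{(j)})$ is a finite sum of linear recurrent sequences whose characteristic roots are nonzero. Through $\C\simeq\Qlb$, it is quasi-recurrent. By Corollary \ref{cor:qr}, the sequence $n\mapsto\delta_n(1,j)$ is then quasi-recurrent. Lemma \ref{lem:qr} and \eqref{eq:large} give $\delta_0(1,j)=0$.
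\end{proof}

\section{Applications}\label{sec:appl}

Let $(G,X)$ be of abelian type, satisfying (H1) and (H2), and let $p$, $\fp$, $f$ be as in Corollary \ref{cor:abelian}.

\begin{corollary}\label{cor:compact}
If $G/A_G$ is anisotropic over $\Q$, then for large $j$,
\[\sum_{(H,s,\eta_0)}\iota(G,H)\sum_{M\neq H}ST^H_M(f_H^{(j)})=0.\]
\end{corollary}

\begin{proof}
The Shimura variety is projective, so $IH^*(V)=H_c^*(V)$. Subtract the formula of Theorem \ref{th:KSZ} from that of Corollary \ref{cor:abelian}.
\end{proof}

For each $H$, decompose the representation $r$ of (T2) into the eigenspaces $r_z$ of $u$. For a Satake parameter $c\rtimes\Frob_p$ of $H$, put
\[L(Y,c,r_z)=\det\bigl(1-Y\,r_z((c\rtimes\Frob_p)^a)\bigr)^{-1}.\]

\begin{corollary}\label{cor:L}
The traces $\Tr(\Fr^j\times f,IH^*(V))$, viewed in $\C$, do not depend on $\ell\neq p$. There are complex numbers $d_H(c)$, almost all zero, such that
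\[\sum_{j\geq1}\Tr(\Fr^j\times f,IH^*(V))\frac{Y^j}{j}=\sum_{(H,s,\eta_0)}\iota(G,H)\sum_cd_H(c)\sum_zz\log L(Y,c,r_z).\]
The $d_H(c)$ are the coefficients of the spectral expansion of $S^H_{\mathrm{disc}}$ at $p$.
\end{corollary}

\begin{proof}
The right side of the formula in Corollary \ref{cor:abelian} does not involve $\ell$. Expand it by Lemma \ref{lem:spectral}, insert (T2), and sum over $j$.
\end{proof}

If $f$ is the unit of the Hecke algebra, the left side is the logarithm of the local $L$-factor of $IH^*(V)$ at $\fp$. One may also take $f$ with trace $1$ on one irreducible Hecke constituent of $IH^*(V)$ and trace $0$ on the others. Such an $f$ has the required form at almost all $p$, and the corollary then gives the local factors of the corresponding isotypic component. Formulas of this kind are obtained for $\mathrm{GSp}_4$ and $\mathrm{GSp}_6$ in \cite[\S6]{M3}.

\section{Appendix: recurrent sequences}

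\begin{definition}\label{def:qr}
A sequence $(a_n)_{n\geq0}$ in $\Qlb$ is \emph{quasi-recurrent} if it is a finite linear combination of sequences of the form $\int_Ya_n(y)\,d\mu(y)$, where:
\begin{itemize}
\item $Y$ is a profinite set and $\mu$ is a $\Z_\ell$-valued measure on $Y$;
\item the $a_n$ are continuous functions from $Y$ to a fixed finite extension $L$ of $\Q_\ell$;
\item the sequence $(a_n(y))_n$ is annihilated by a monic polynomial $P_y\in L[T]$ of fixed degree, which depends continuously on $y$ and satisfies $P_y(0)\neq0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:qr}
A quasi-recurrent sequence that vanishes for all large $n$ is zero.
\end{lemma}

\begin{proof}
By taking a disjoint union, and multiplying the $P_y$ by powers of $T-1$, we may assume that $(a_n)$ is a single integral. Let $r$ be the degree of the $P_y$. The field $L$ has finitely many extensions of degree at most $r$, so we may enlarge $L$ to contain all the roots of all the $P_y$. By compactness, the absolute values of these roots take finitely many values $|u_1|<\dots<|u_k|$, with $u_i\in L^\times$.

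Let $e$ be the order of the multiplicative group of the residue field of $L$. The polynomial $1-(T/u_i)^e$ takes values in the maximal ideal at elements of $L$ of absolute value $|u_i|$. It takes unit values at elements of smaller absolute value. We can therefore choose positive integers $m_1,\dots,m_k$, each large in terms of the preceding ones, such that
\[Q(T)=\prod_i\bigl(1-(T/u_i)^e\bigr)^{m_i}\]
sends every root of every $P_y$ into the maximal ideal. Note that $Q(0)=1$.

Let $A_y$ be the companion matrix of $P_y$. The matrices $Q(A_y)$ are uniformly bounded, and their characteristic polynomials are congruent to $T^r$ modulo the maximal ideal. By the Cayley--Hamilton theorem, $Q(A_y)^N$ tends to $0$ uniformly in $y$. If $S$ denotes the shift of sequences, it follows that $(Q(S)^Na)_n\to0$ as $N\to\infty$, for each $n$.

Suppose that $a_i=0$ for all $i>n$. Since $Q(0)=1$, we have $(Q(S)^Na)_n=a_n$ for every $N$. Hence $a_n=0$, and the lemma follows by descending induction on $n$.
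\end{proof}

\end{document}
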